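\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\ii}{{\rm i}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The Runge--Gross theorem without analyticity]{Inverse potential problems for the many-body Schr\"odinger equation: the Runge--Gross theorem for typical states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35R30, 35Q41, 35R60, 81V70}

\keywords{Runge--Gross theorem, time-dependent density functional theory, Coulomb interaction, Gaussian random field, uniqueness}

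\begin{abstract}
The Runge--Gross theorem asserts that, for a given initial state, the one-particle density of a quantum many-body system determines the time-dependent external potential. Its classical proof needs analyticity in time and breaks down at Coulomb singularities. We remove both restrictions for typical initial states in dimensions $d\le3$: for almost every Gaussian random state on the torus, and for a dense $G_\delta$ set of finite-energy states on the torus or in the whole space. The exceptional set does not depend on the potentials. For three or more particles the density also determines the interaction. The proof correlates the density with a single realization of the initial state at shifted frequencies and averages over a frequency band.
\end{abstract}

\maketitle

\section{Introduction}

Time-dependent density functional theory is a standard tool for computing the dynamics of electrons in molecules and solids. It describes a solution of the $N$-body Schr\"odinger equation
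\begin{equation}\label{eq:S}
\ii\partial_t\Psi_t=H_N(t)\Psi_t,\qquad H_N(t)=\sum_{l=1}^N\big(-\Delta_{x_l}+V(t,x_l)\big)+\sum_{l<l'}w(x_l-x_{l'}),
\end{equation}
through the one-particle density $\rho(t,x)$ alone. The theory rests on a uniqueness statement for an inverse problem, due to Runge and Gross \cite{RG}: two external potentials that produce the same density from the same initial state differ by a function of time only.

The argument of \cite{RG} compares Taylor coefficients at $t=0$. It therefore needs potentials that are analytic in time and densities that are infinitely differentiable in time. Fournais, Lampart, Lewin, and S{\o}rensen \cite{FLLS} identified smoothness conditions under which it is rigorous. They also showed that for the Coulomb interaction the expansion exists, in general, only to finite order. Analyticity has been removed on lattices \cite{FT} and for the linear response of a ground state \cite{vL01}. A fixed-point approach to the continuum problem was proposed in \cite{RvL}, but it relies on estimates that are assumed rather than proved; see the review \cite{RPvL}. To our knowledge, the continuum many-body problem has remained open for general non-analytic potentials, even smooth ones, and it has remained open for Coulomb systems.

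Our approach comes from inverse problems for random fields. Li, Li, and Wang \cite{LLW}, following \cite{LPS,CHL}, multiply the far-field patterns of a microlocally isotropic Gaussian source at two frequencies a fixed distance apart and average the product over a high frequency band. Distant frequencies decorrelate, so one realization yields the principal symbols of the covariance and relation operators. We use the same averages for another purpose. The random field is now the known initial state, and it is correlated with the density. We obtain three results.
\begin{enumerate}
\item On $\T^d$, $d\le3$, the Runge--Gross theorem holds for $N\ge2$ and almost every Gaussian initial state. If $N\ge3$, the density determines $w$ as well (Theorem \ref{thm:gauss}).
\item On $\R^d$ and $\T^d$, $d\le 3$, the same is true for a dense $G_\delta$ set of initial states in $H^s$, $0<s<2$, and in particular in the energy space (Theorem \ref{thm:generic}).
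\item For non-interacting (Kohn--Sham) systems on $\T^d$, the theorem holds for almost every Slater determinant of Gaussian orbitals (Theorem \ref{thm:KS}).
\end{enumerate}

The potentials may contain Coulomb nuclei, the Coulomb interaction, and a driving term that is merely integrable in time. One set of initial states serves for all of them, so the potentials may even depend on the state. For potentials that are smoother in space, the states may have any finite smoothness. Our statements concern typical states. They cover arbitrarily small random perturbations of a ground state on the torus, but not the ground state itself.

The mechanism is that of holography \cite{Gabor}. A typical state contains, with small amplitude, one very fast particle. This particle moves freely and serves as a reference wave. Its interference with the rest of the state is recorded in the density, and the band average extracts the lost phases. The free motion of fast particles is also the basis of the Enss--Weder method in inverse scattering \cite{EW}. In that method, and in the initial-to-final-state problem \cite{CR,CCPZ}, the data are wave functions for all initial states. Here we have one initial state and observe only its density.

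Section 2 fixes notation. Section 3 treats the direct problem and gives a deterministic condition on the initial state that implies uniqueness. Sections 4--6 deal with Gaussian states, generic states, and Slater determinants, and Section 7 lists what remains open.

\section{Preliminaries}

This section recalls the fermionic formalism and introduces the high frequency waves used as probes.

\subsection{Many-particle states}

Let $1\le d\le3$, and let $X$ be $\R^d$ or $\T^d=(\R/2\pi\Z)^d$, the latter with normalized measure. We write $f(x)=\int_{\hat X}\hat f(k)e^{\ii k\cdot x}dk$, where $\hat X$ is $\R^d$, or $\Z^d$ with counting measure. Put $D=-\ii\nabla$ and $S_t=e^{\ii t\Delta}$. A \emph{test function} is a function with $\hat f\in C_0^\infty(\R^d)$ if $X=\R^d$, and a trigonometric polynomial if $X=\T^d$.

Let $\mathfrak h=L^2(X;\mathbb C^q)$, where $q\ge1$ is the number of spin states. Let $\cH_n$ be the antisymmetric subspace of $\mathfrak h^{\otimes n}$, with orthogonal projection $P_n$, and let $\cH_0=\mathbb C$. Inner products are antilinear in the first argument. With $\Lambda=(1-\Delta)^{1/2}$ on $X^n$, we set $\|\Xi\|_s=\|\Lambda^s\Xi\|$ and $\cH_n^s=\cH_n\cap H^s$.

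The creation operator is $a^*(f)\eta=\sqrt n\,P_n(f\otimes\eta)$ for $\eta\in\cH_{n-1}$, and $a(f)$ is its adjoint. Both have norm at most $\|f\|$, and
\begin{equation}\label{eq:CAR}
a^*(f)a^*(g)=-a^*(g)a^*(f),\qquad a(f)a^*(g)+a^*(g)a(f)=\ip fg .
\end{equation}
Let $\cD_n$ be the span of the vectors $a^*(f_1)\cdots a^*(f_n)1$ with test functions $f_l\in\mathfrak h$. It is dense in every $\cH_n^s$.

For a scalar function $F$, let $M(F)$ be multiplication by $\sum_lF(x_l)$. The density of $\Psi_t$ is defined by
\[
\int_XF(x)\rho(t,x)dx=\ip{\Psi_t}{M(F)\Psi_t},\qquad F\in L^\infty(X).
\]
We do not normalize states, since uniqueness is unaffected by a scalar factor. H\"older's inequality and the Sobolev embedding in one particle variable give
\begin{equation}\label{eq:sob}
\|M(F)\Xi\|\le C\|F\|_{L^p}\|\Xi\|_s,\qquad s>0,\quad \max\{2,d/s\}<p<\infty .
\end{equation}

Throughout, $\sigma\ge2$ is a fixed integer; for Coulomb systems $\sigma=2$. For $Q\ge1$ and $0<\nu<\sigma$, define
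\[
\|\Psi\|_{\nu,Q}=\|\min\{1,\Lambda/Q\}^\nu\Psi\|,\qquad [\Xi]_Q=\|\Xi\|+Q^\sigma\|\Xi\|_{-\sigma}.
\]
Then $\|\Psi\|_{\nu,Q}\le\min\{\|\Psi\|,Q^{-\nu}\|\Psi\|_\nu\}$. The Cauchy--Schwarz and H\"older inequalities on the Fourier side yield
\begin{equation}\label{eq:pair}
|\ip\Psi\Xi|\le\|\Psi\|_{\nu,Q}\,\|\max\{1,Q/\Lambda\}^\nu\Xi\|\le\|\Psi\|_{\nu,Q}\,\|\Xi\|^{1-\nu/\sigma}[\Xi]_Q^{\nu/\sigma}.
\end{equation}
Adding a particle increases $\Lambda$, so
\begin{equation}\label{eq:create}
[a^*(\varphi)\eta]_Q\le\sqrt n\,\|\varphi\|\,[\eta]_Q,\qquad\varphi\in\mathfrak h,\ \eta\in\cH_{n-1}.
\end{equation}

\subsection{Fast sequences}

\begin{definition}
A sequence of scalar or $\mathbb C^q$-valued test functions $f_j$ is called fast, with scales $Q_j\to\infty$, if
\begin{itemize}
\item[(F1)] $\hat f_j$ is supported in $\{|k|\ge Q_j-C\}$ for some constant $C$;
\item[(F2)] $\sup_j\sup_{t\in\R}\|S_tf_j\|_{L^p}<\infty$ for every $2\le p<\infty$;
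\item[(F3)] $\|\mathbf 1_{\{|\ell\cdot D|\le R\}}f_j\|\to0$ for every $\ell\in\hat X\setminus\{0\}$ and $R>0$.
\end{itemize}
\end{definition}

For large $j$ the vector $a^*(f_j)\eta$ has its spectrum in $\{\Lambda\ge Q_j/2\}$. Hence
\begin{equation}\label{eq:osc}
[a^*(f_j)\eta]_{Q_j}\le C\|\eta\|.
\end{equation}

\begin{lemma}\label{lem:fast}
Let $f_j$ be fast.

(i) The sequences $\overline{f_j}$ and $S_tf_j$, and the product of $f_j$ with a fixed test function (one factor being scalar), are fast with the same scales.

(ii) Let $b$ be a scalar test function, with mean zero if $X=\T^d$. Let $t\in\R$ and let $I$ be a bounded interval. For $2\le p<\infty$, the functions $h_j=\int_IS_{t-t'}(bS_{t'}f_j)dt'$ satisfy $\|h_j\|_{L^p}\to0$ and $\|h_j\|_{L^p}\le C_p|I|$, with $C_p$ independent of $j$, $t$, and $I$.
\end{lemma}

\begin{proof}
We use the Galilean identity
\begin{equation}\label{eq:gal}
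S_t(e^{\ii\ell\cdot x}f)=e^{\ii\ell\cdot x}e^{-\ii t(2\ell\cdot D+|\ell|^2)}S_tf .
\end{equation}
The right side is a translate of $S_tf$ times a unimodular function. Thus $\|S_t(bf)\|_{L^p}\le\|\hat b\|_{L^1}\|S_tf\|_{L^p}$. This gives (F2) for products and the bound in (ii). Multiplication by a test function shifts frequencies by a bounded amount, so it preserves (F1) and (F3). The other claims in (i) are immediate.

By \eqref{eq:gal} and integration in $t'$,
\[
\|h_j\|\le\int_{\hat X}|\hat b(\ell)|\,\Big\|\min\Big\{|I|,\frac2{|2\ell\cdot D+|\ell|^2|}\Big\}f_j\Big\|\,d\ell .
\]
The integrand tends to zero for each $\ell\ne0$ by (F3). Dominated convergence gives $\|h_j\|\to0$, and interpolation with the $L^{2p}$ bound finishes the proof.
\end{proof}

\section{Interacting particles}

All arguments in this section are deterministic and apply to both choices of $X$.

\subsection{The direct problem}

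Let $\cL=L^{r_1}(X)+L^{r_2}(X)$ with $2<r_1\le r_2<\infty$. The exponents may depend on the potentials. Since $d\le3$, multiplication by $v(x_l)$ or $v(x_l-x_{l'})$ maps $H^2$ to $L^2$ with norm at most $C\|v\|_{\cL}$, and it is $\Delta$-bounded with relative bound zero.

\begin{definition}\label{def:adm}
Let $V\in L^1(0,T;\cL)$ and $w\in\cL$ be real, with $w$ even. If $X=\T^d$, let $V(t,\cdot)$ and $w$ have mean zero. The pair $(V,w)$ is called admissible if for $1\le n\le N$ there are unitary operators $U_n(t)$, $0\le t\le T$, on $\mathfrak h^{\otimes n}$ such that
\begin{itemize}
\item[(a)] for $\Xi\in H^2$, the function $U_n(\cdot)\Xi$ lies in $L^\infty(0,T;H^2)$, is absolutely continuous in $L^2$, equals $\Xi$ at $t=0$, and solves $\ii\partial_tU_n\Xi=H_nU_n\Xi$ almost everywhere;
\item[(b)] $U_n(t)$ and $U_n(t)^*$ are bounded on $H^\sigma$ for each $t$.
\end{itemize}
We put $U_0(t)=1$.
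\end{definition}

Adding a function of $t$ to $V$, or a constant to $w$, does not change the density. The definition removes this freedom, by decay on $\R^d$ and by the mean on $\T^d$.

Let $\Theta$ have the regularity in (a). Since $H_n$ is symmetric, differentiating $\|\Theta(t)-U_n(t)\Theta(0)\|^2$ gives
\begin{equation}\label{eq:energy}
\|\Theta(t)-U_n(t)\Theta(0)\|\le\int_0^t\|(\ii\partial_{t'}-H_n(t'))\Theta(t')\|dt'.
\end{equation}
In particular $U_n$ is unique, so it commutes with $P_n$. Both $U_n$ and $U_n^*$ are strongly continuous. By (b), duality, and interpolation, they are bounded on $H^s$ for $|s|\le\sigma$. Consequently
\begin{equation}\label{eq:Uosc}
[U_n(t)\Xi]_Q+[U_n(t)^*\Xi]_Q\le C[\Xi]_Q
\end{equation}
with $C$ independent of $Q$.

\begin{theorem}\label{thm:direct}
Let $V$ and $w$ be as in the first two sentences of Definition \ref{def:adm}. The pair is admissible in each of the following cases:

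(i) $\sigma=2$ and $V=V_1+V_2$, with real $V_1\in C^1([0,T];\cL)$ and $V_2\in L^1(0,T;W^{2,\infty})$;

(ii) $V\in L^1(0,T;W^{\sigma,\infty})$ and $w\in W^{\sigma,\infty}$.
\end{theorem}

\begin{proof}
In case (i), the operators $H_n(t)-M(V_2(t))$ are self-adjoint on the fixed domain $H^2$ and are of class $C^1$ in $t$ as maps $H^2\to L^2$. By Kato's theorem \cite[Chapter 5, Theorem 4.8]{Pazy}, applied forward and backward in time, such a family has a unitary propagator $\tilde U$. Moreover, $\tilde U$ and $\tilde U^*$ are strongly continuous on $H^2$, and $\tilde U$ gives classical solutions for data in $H^2$.

The symmetric operator $Y=\tilde U^*M(V_2)\tilde U$ is bounded on $L^2$ and on $H^2$, with norms integrable in time. The Dyson series for $\ii Z'=YZ$, $Z(0)=1$, and for $Z^{-1}$ therefore converge in both spaces. We take $U_n=\tilde UZ$. In case (ii), the same argument works in $H^\sigma$, with the free propagator as $\tilde U$ and all potentials placed in $Y$.
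\end{proof}

On $\R^3$ we have $|x|^{-1}\in L^{5/2}+L^4$, and the periodic Coulomb potential lies in $L^{5/2}(\T^3)$. So case (i) includes electrons with Coulomb repulsion in the field of fixed point nuclei.

The next lemma says that a fast particle feels neither the external potential nor the other particles.

\begin{lemma}\label{lem:dec}
Let $(V,w)$ be admissible and let $f_j\in\mathfrak h$ be fast. For $1\le n\le N$, $\eta\in\cH_{n-1}$, and $t\in[0,T]$,
\[
\|U_n(t)a^*(f_j)\eta-a^*(S_tf_j)U_{n-1}(t)\eta\|\to0 .
\]
\end{lemma}

\begin{proof}
By density we may take $\eta\in H^2$. Put $\eta(t)=U_{n-1}(t)\eta$. Since $U_n$ commutes with $P_n$, it suffices to show that $U_n(t)(f_j\otimes\eta)-S_tf_j\otimes\eta(t)\to0$.

Let $x$ be the position of the first particle, and let $y$ collect the positions and spins of the others. Then
\[
H_n=-\Delta_x+H_{n-1}+B,\qquad B(t,x,y)=V(t,x)+\sum_lw(x-y_l),
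\]
and $\beta(t)=\sup_y\|B(t,\cdot,y)\|_{\cL}$ is integrable. Let $\mathcal E=L^2_y(\cL_x)$, where on the torus we use the mean-zero subspace of $\cL$. With $1/p_i+1/r_i=1/2$ and $\|f\|_*=\max_i\|f\|_{L^{p_i}}$, H\"older's inequality gives
\[
\|f(x)G(x,y)\|\le\|f\|_*\|G\|_{\mathcal E}.
\]

The function $G(t)=B(t)\eta(t)$ belongs to $L^1(0,T;\mathcal E)$. Fix $\delta>0$. We can approximate $G$ within $\delta$ in this space by a finite sum
\[
G_\delta(t)=\sum_l\mathbf 1_{I_l}(t)\,b_l(x)\,\eta_l(t,y),\qquad\eta_l(t)=U_{n-1}(t)\eta_l,
\]
with intervals $I_l$, functions $b_l$ as in Lemma \ref{lem:fast}(ii), and $\eta_l\in H^2$. Indeed, sums of terms $\mathbf 1_I(t)b(x)\zeta(y)$ are dense. After subdividing $I$, strong continuity allows us to replace $\zeta$ by $U_{n-1}(t)U_{n-1}(t_I)^*\zeta$ with $t_I\in I$. Finally, $U_{n-1}(t_I)^*\zeta$ can be approximated by elements of $H^2$.

Define
\begin{gather*}
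h_{j,l}(t)=-\ii\int_{I_l\cap[0,t]}S_{t-t'}(b_lS_{t'}f_j)dt',\\
\Theta_j(t)=S_tf_j\otimes\eta(t)+\sum_lh_{j,l}(t)\otimes\eta_l(t).
\end{gather*}
Then $\Theta_j$ has the regularity in (a), $\Theta_j(0)=f_j\otimes\eta$, and
\[
(\ii\partial_t-H_n)\Theta_j=(S_tf_j)(G_\delta-G)-\sum_lB\,\big(h_{j,l}\otimes\eta_l(t)\big).
\]
By (F2), the norm of the right side in $L^1(0,T;L^2)$ is at most
\[
C\delta+\sum_l\|\eta_l\|\int_0^T\beta(t)\|h_{j,l}(t)\|_*dt,
\]
with $C$ independent of $\delta$. By Lemma \ref{lem:fast}(ii) and dominated convergence, the integrals tend to zero, and so does $\|h_{j,l}(t)\|$. Now \eqref{eq:energy} gives
\[
\limsup_{j\to\infty}\|U_n(t)(f_j\otimes\eta)-S_tf_j\otimes\eta(t)\|\le C\delta,
\]
and $\delta$ is arbitrary.
\end{proof}

\subsection{The inverse problem}

Let $\Psi\in\cH_N$ be the initial state, and put $\Psi_t=U_N(t)\Psi$. We say that $\Psi$ has the \emph{Runge--Gross property} if the following holds for every $T>0$: whenever two admissible pairs $(V,w)$ and $(V',w')$ produce the same density on $[0,T]$, we have $V=V'$, and also $w=w'$ if $N\ge3$.

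The following condition on $\Psi$ does not involve any potential.

\begin{definition}\label{def:ref}
Let $\Psi\in\cH_N^s$ for some $s>0$, and let $t\ge0$, $\mu\in\cD_1$, $\chi\in\cH_{N-1}$. A scalar fast sequence $F_j$ with scales $Q_j$ is a reference sequence of $\Psi$ for $(t,\mu,\chi)$ if there are $\epsilon_j>0$ and $\nu\in(0,\sigma)$ such that
\begin{equation}\label{eq:R1}
\|\Psi\|_{\nu,Q_j}\le C\epsilon_j
\end{equation}
and, for all $\phi\in\cD_1$ and $\eta\in\cH_{N-1}$,
\begin{align}
\epsilon_j^{-1}\ip{\Psi}{a^*(S_{-t}(F_j\phi))\eta}&\to\ip\mu\phi\ip\chi\eta,\label{eq:R2}\\
\epsilon_j^{-1}\ip{\Psi}{a^*(S_{-t}(\overline{F_j}\phi))\eta}&\to0.\label{eq:R3}
\end{align}
The state $\Psi$ is called resolving at time $t$ if it has a reference sequence for every $(t,\mu,\chi)$ with $\mu\in\mathcal M$ and $\chi\in\mathcal X$, where $\mathcal M\subset\cD_1\setminus\{0\}$ and $\mathcal X$ have dense spans in $\mathfrak h$ and $\cH_{N-1}$.
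\end{definition}

By \eqref{eq:pair}, \eqref{eq:osc}, and \eqref{eq:R1}, the left sides of \eqref{eq:R2}--\eqref{eq:R3} are $O(\|\eta\|)$ uniformly in $j$. It is therefore enough to check these limits for $\eta$ in a set with dense span.

For the rest of this section we fix an admissible pair and $t\in[0,T]$. We write $U_n=U_n(t)$ and
\[
A_n(\varphi)=U_{n-1}^*\,a(\varphi)\,U_n:\cH_n\to\cH_{n-1},\qquad\varphi\in\mathfrak h .
\]

\begin{lemma}\label{lem:prop}
Let $F_j$ be a reference sequence of $\Psi$ for $(t,\mu,\chi)$. Then
\begin{equation}\label{eq:P1}
|\ip{\Psi_t}\Xi|\le C\epsilon_j[\Xi]_{Q_j},\qquad\Xi\in\cH_N,
\end{equation}
and, for $\phi\in\cD_1$ and $\eta\in\cH_{N-1}$,
\begin{equation}\label{eq:P2}
\begin{aligned}
\epsilon_j^{-1}\ip{\Psi_t}{a^*(F_j\phi)\eta}&\to\ip\mu\phi\ip{U_{N-1}\chi}\eta,\\
\epsilon_j^{-1}\ip{\Psi_t}{a^*(\overline{F_j}\phi)\eta}&\to0 .
\end{aligned}
\end{equation}
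\end{lemma}

\begin{proof}
We have $\ip{\Psi_t}\Xi=\ip\Psi{U_N^*\Xi}$, so \eqref{eq:P1} follows from \eqref{eq:pair}, \eqref{eq:Uosc}, and \eqref{eq:R1}. Let $g_j$ be $F_j\phi$ or $\overline{F_j}\phi$, and put
\[
\Xi_j=U_N^*a^*(g_j)\eta-a^*(S_{-t}g_j)U_{N-1}^*\eta .
\]
Lemmas \ref{lem:fast}(i) and \ref{lem:dec} give $\|\Xi_j\|\to0$, while $[\Xi_j]_{Q_j}$ is bounded by \eqref{eq:osc} and \eqref{eq:Uosc}. Since $\nu<\sigma$, \eqref{eq:pair} and \eqref{eq:R1} imply $\ip\Psi{\Xi_j}=o(\epsilon_j)$. Now apply \eqref{eq:R2}--\eqref{eq:R3} to $U_{N-1}^*\eta$.
\end{proof}

\begin{theorem}\label{thm:formula}
Let $N\ge1$, and let $F_j$ be a reference sequence of $\Psi$ for $(t,\mu,\chi)$. For every admissible pair,
\begin{equation}\label{eq:formula}
\lim_{j\to\infty}\frac1{\epsilon_j}\int_XF_j(x)\rho(t,x)dx=\ip\chi{A_N(\mu)\Psi}.
\end{equation}
\end{theorem}

\begin{proof}
We may assume $s\le\sigma$, so that $\Psi_t\in\cH_N^s$. Given $\delta>0$, write $\Psi_t=L+R$ with $L\in\cD_N$ and $\|R\|_s\le\delta$. Then
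\begin{equation}\label{eq:four}
\begin{aligned}
\int_XF_j\rho\,dx={}&\ip{\Psi_t}{M(F_j)L}+\ip{M(\overline{F_j})L}{\Psi_t}\\
&-\ip L{M(F_j)L}+\ip R{M(F_j)R}.
\end{aligned}
\end{equation}
Choose a finite orthonormal family $\phi_i\in\cD_1$ whose span contains $\mu$ and all the test functions from which $L$ is built. For every bounded $F$,
\[
M(F)L=\sum_ia^*(F\phi_i)a(\phi_i)L .
\]
By \eqref{eq:P2}, the first term of \eqref{eq:four}, divided by $\epsilon_j$, tends to
\[
\sum_i\ip\mu{\phi_i}\ip{U_{N-1}\chi}{a(\phi_i)L}=\ip{U_{N-1}\chi}{a(\mu)L},
\]
which is within $C\delta$ of the right side of \eqref{eq:formula}. The second term is $o(\epsilon_j)$, again by \eqref{eq:P2}. The third vanishes for large $j$ by (F1).

For the fourth term, put $R''=\mathbf 1_{\{\Lambda>Q_j/4\}}R$ and $R'=R-R''$. For large $j$ we have $R''=\mathbf 1_{\{\Lambda>Q_j/4\}}\Psi_t$. Taking $\Xi=R''$ in \eqref{eq:P1} gives $\|R''\|\le C\epsilon_j$. Also $\ip{R'}{M(F_j)R'}=0$ for large $j$ by (F1). Hence \eqref{eq:sob} and (F2) yield
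\[
|\ip R{M(F_j)R}|\le\|R''\|\big(\|M(F_j)R\|+\|M(\overline{F_j})R'\|\big)\le C\epsilon_j\delta .
\]
The constants do not depend on $\delta$, and \eqref{eq:formula} follows.
\end{proof}

The right side of \eqref{eq:formula} still involves the unknown many-body propagators. We now remove the particles one at a time.

\begin{theorem}\label{thm:unique}
Let $N\ge2$. If $\Psi$ is resolving at time $t$, then two admissible pairs with the same density at time $t$ have the same one-particle propagator $U_1(t)$. If $\Psi$ is resolving at a dense set of times in $[0,\infty)$, then it has the Runge--Gross property.
\end{theorem}

\begin{proof}
Call a quantity \emph{determined} if it is the same for all admissible pairs with the given $\rho(t,\cdot)$. Reference sequences do not depend on the pair. So by Theorem \ref{thm:formula} and density, $A_N(\varphi)\Psi$ is determined for every $\varphi\in\mathfrak h$.

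Let $f_j\in\mathfrak h$ be fast, let $2\le n\le N$, and let $\eta\in\cH_{n-2}$. Using Lemma \ref{lem:dec}, then \eqref{eq:CAR}, and then Lemma \ref{lem:dec} again, we find
\begin{align}
A_n(\varphi)^*a^*(f_j)\eta&=U_n^*a^*(\varphi)a^*(S_tf_j)U_{n-2}\eta+o(1)\notag\\
&=-U_n^*a^*(S_tf_j)a^*(\varphi)U_{n-2}\eta+o(1)\notag\\
&=-a^*(f_j)A_{n-1}(\varphi)^*\eta+\Xi_j,\qquad\|\Xi_j\|\to0.\label{eq:comm}
\end{align}
Moreover, $[\Xi_j]_{Q_j}$ is bounded by \eqref{eq:create}, \eqref{eq:osc}, and \eqref{eq:Uosc}.

First take $n=N$. Let $F_j$ be a reference sequence for $(t,\mu,\chi)$ with $\mu\in\mathcal M$ and $\chi\in\mathcal X$, and let $f_j=S_{-t}(F_j\mu)$. Then $\ip\Psi{\Xi_j}=o(\epsilon_j)$ by \eqref{eq:pair} and \eqref{eq:R1}. Hence \eqref{eq:R2} gives
\[
\epsilon_j^{-1}\ip{A_N(\varphi)\Psi}{a^*(f_j)\eta}\to-\|\mu\|^2\ip{A_{N-1}(\varphi)\chi}\eta .
\]
The left side is determined. Since $\mathcal X$ has dense span, the whole operator $A_{N-1}(\varphi)$ is determined.

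Next suppose that the operator $A_n(\varphi)$ is determined for some $n$ with $2\le n\le N-1$. Take a fast sequence with $\|f_j\|=1$, for example $f_j=e^{\ii k_j\cdot x}\phi$ with a unit vector $\phi\in\cD_1$ and $k_j=(j,\dots,j^d)$. It is fast by \eqref{eq:gal}, and because $|\ell\cdot k_j|\to\infty$ for $\ell\ne0$. For $\chi\in\cH_{n-1}$ we have $a(f_j)\chi\to0$ by (F1). Thus \eqref{eq:comm} and \eqref{eq:CAR} give
\[
\ip{A_n(\varphi)a^*(f_j)\chi}{a^*(f_j)\eta}\to-\ip{A_{n-1}(\varphi)\chi}\eta .
\]
By induction, $A_n(\varphi)$ is determined for $1\le n\le N-1$. Since $A_1(\varphi)f=\ip\varphi{U_1f}$, so is $U_1$. If $N\ge3$, then $a(\varphi)U_2=U_1A_2(\varphi)$ shows that $U_2$ is determined on $\cH_2$.

Finally, let two admissible pairs have the same density on $[0,T]$. Then $U_1(t)=U_1'(t)$ for a dense set of times, and by continuity for all $t$. Subtracting the two equations in (a) gives $(V-V')(t)U_1(t)f=0$ for almost every $t$ and all $f$ in a countable dense subset of $H^2$. Since $U_1(t)$ is an isomorphism of $H^2$, we obtain $V=V'$. If $N\ge3$, the same argument for $U_2$ shows that $(w-w')(x_1-x_2)$ annihilates $\cH_2^2$. Applying it to $a^*(f)g$, where $f$ and $g$ are smooth with disjoint compact supports, we obtain $w=w'$.
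\end{proof}

\section{Gaussian initial states}

In this section $X=\T^d$. For $\alpha=(k,\varsigma)\in\Z^d\times\{1,\dots,q\}$, let $e_\alpha$ be $e^{\ii k\cdot x}$ times the $\varsigma$th unit vector of $\mathbb C^q$. Fix an ordering of the indices. The Slater determinants $e_I=\prod_{\alpha\in I}a^*(e_\alpha)1$ with $|I|=n$ form an orthonormal basis of $\cH_n$. Put
\[
c_\alpha=c_k=\langle k\rangle^{-m/2},\qquad\langle k\rangle=(1+|k|^2)^{1/2},\qquad c_I=\prod_{\alpha\in I}c_\alpha .
\]

\begin{assumption}\label{as:gauss}
Let $d<m<d+2\sigma$, $\lambda>0$, and $\Psi_*\in\cH_N^\sigma$. The initial state is
\[
\Psi=\Psi_*+\lambda\Gamma,\qquad\Gamma=\sum_{|I|=N}c_I\zeta_Ie_I,
\]
where the $\zeta_I$ are independent standard complex Gaussian variables.
\end{assumption}

We shall see that $\Psi\in\cH_N^s$ almost surely for $s<s_*:=(m-d)/2$. In particular, $\Psi$ has finite energy if $m>d+2$. When $\sigma=2$, the mean $\Psi_*$ may be any eigenfunction of a Coulomb Hamiltonian.

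For $|J|=N-1$ and $(k,\varsigma)\notin J$, define $\zeta_k^{\varsigma,J}=\pm\zeta_{J\cup\{(k,\varsigma)\}}$ by
\begin{equation}\label{eq:coef}
\ip{a^*(e_{(k,\varsigma)})e_J}\Gamma=c_Jc_k\zeta_k^{\varsigma,J}.
\end{equation}
Up to finitely many modes, the field $g^{\varsigma,J}=\sum_kc_k\zeta_k^{\varsigma,J}e^{\ii k\cdot x}$ has covariance operator $(1-\Delta)^{-m/2}$, and its relation operator is zero. It is a periodic version of the microlocally isotropic fields in \cite{LLW}. Two sequences with $(\varsigma,J)\ne(\varsigma',J')$ involve disjoint sets of the variables $\zeta_I$ once $|k|$ exceeds all frequencies in $J\cup J'$. In that range they are independent.

For $Q\in\mathbb N$, let $B_Q=\{k\in\Z^d:Q\le|k|<2Q\}$ and $n_Q=|B_Q|\asymp Q^d$. Part (ii) of the next lemma is the counterpart of the covariance and relation averages of \cite{LLW}.

\begin{lemma}\label{lem:erg}
Let $(\zeta_k)$ and $(\zeta_k')$ be sequences of independent standard complex Gaussians, defined for large $|k|$. Suppose that the two sequences are either equal or independent. The following hold almost surely.

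(i) For given bounded deterministic weights $\omega_{Q,k}$, the sequence
\[
G_Q=n_Q^{-1/2}\sum_{k\in B_Q}\omega_{Q,k}\zeta_ke^{\ii k\cdot x}
\]
is fast with scales $Q$.

(ii) For every $\ell\in\Z^d$, uniformly in $t\in\R$ as $Q\to\infty$,
\begin{align}
\frac1{n_Q}\sum_{k\in B_Q}\frac{c_{k+\ell}}{c_k}e^{\ii t(|k+\ell|^2-|k|^2)}\zeta_k\overline{\zeta'_{k+\ell}}&\to\begin{cases}1,&\ell=0,\ \zeta'=\zeta,\\0,&\text{otherwise},\end{cases}\label{eq:cov}\\
\frac1{n_Q}\sum_{k\in B_Q}\frac{c_{\ell-k}}{c_k}e^{\ii t(|\ell-k|^2+|k|^2)}\overline{\zeta_k\zeta'_{\ell-k}}&\to0.\label{eq:rel}
\end{align}
\end{lemma}

\begin{proof}
(i) Condition (F1) is clear. By the Borel--Cantelli lemma, $\max_{k\in B_Q}|\zeta_k|^2=O(\log Q)$ almost surely. For $\ell\ne0$, only $O(Q^{d-1})$ points of $B_Q$ satisfy $|\ell\cdot k|\le R$. This proves (F3).

For (F2), fix an integer $p\ge2$. Each value of $S_tG_Q$ is a centered Gaussian of bounded variance, so $\E\|S_tG_Q\|_{L^p}\le C_p$. As a function of $(\zeta_k)_{k\in B_Q}\in\mathbb C^{n_Q}$, this norm is Lipschitz with constant $Cn_Q^{-1/p}$, by interpolation between $p=2$ and $p=\infty$. Gaussian concentration for Lipschitz functions \cite{Ledoux} gives
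\[
\mathbb P\big(\|S_tG_Q\|_{L^p}>C_p+1\big)\le\exp(-cn_Q^{2/p}).
\]
Apply this at $Q^4$ equally spaced times in $[0,2\pi]$ and use the Borel--Cantelli lemma. The bound extends to all times, because $S_t$ is $2\pi$-periodic and
\[
\|\partial_tS_tG_Q\|_{L^\infty}=O\big(Q^2n_Q^{1/2}\sqrt{\log Q}\big)=O(Q^4).
\]

(ii) In each case the expectation of the left side equals the stated limit. Let $Y_Q(t)$ be the left side minus its expectation. The centered summands have uniformly bounded moments, and each shares a Gaussian variable with at most two others. Expand $\E|Y_Q(t)|^8$. A term vanishes unless each of its eight factors shares a variable with another factor, and there are $O(n_Q^4)$ such terms. Thus $\E|Y_Q(t)|^8\le Cn_Q^{-4}\le CQ^{-4}$. Since $Y_Q$ is a trigonometric polynomial in $t$ of degree $O(Q^2)$, Nikolskii's inequality gives
\[
\E\sup_t|Y_Q(t)|^8\le CQ^2\int_0^{2\pi}\E|Y_Q(t)|^8dt\le CQ^{-2}.
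\]
This is summable in $Q$, so $\sup_t|Y_Q(t)|\to0$ almost surely.
\end{proof}

\begin{lemma}\label{lem:gauss}
Let $N\ge1$ and let $\Psi$ satisfy Assumption \ref{as:gauss}. Almost surely, for all $t\ge0$, $\tau\in\Z^d$, $\varsigma$, and $J$, the functions
\[
F_Q=Q^{-m/2}n_Q^{-1/2}\sum_{k\in B_Q}c_k^{-1}\zeta_k^{\varsigma,J}e^{-\ii t|k|^2}e^{\ii(k-\tau)\cdot x}
\]
form a reference sequence of $\Psi$ for $(t,e_{(\tau,\varsigma)},e_J)$, with $\epsilon_Q=\lambda c_JQ^{-m/2}n_Q^{1/2}\asymp Q^{-s_*}$.
\end{lemma}

\begin{proof}
We have $F_Q=e^{-\ii\tau\cdot x}S_tG_Q$, where $G_Q$ is as in Lemma \ref{lem:erg}(i) with the bounded weights $Q^{-m/2}c_k^{-1}$. So $F_Q$ is fast by Lemma \ref{lem:fast}(i).

Let $Z_i$ be the sum of $c_I^2|\zeta_I|^2$ over those $I$ whose largest $\langle k\rangle$ lies in $[2^i,2^{i+1})$. On the corresponding $e_I$ we have $\Lambda\asymp2^i$. Since $\sum_\alpha c_\alpha^2<\infty$,
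\[
\E Z_i\le C2^{i(d-m)},\qquad{\rm Var}\,Z_i\le C2^{i(d-2m)}.
\]
By Chebyshev's inequality and the Borel--Cantelli lemma, $Z_i=O(2^{-2is_*})$ almost surely. Hence $\Gamma\in\cH_N^s$ for $s<s_*$. For a fixed $\nu\in(s_*,\sigma)$,
\[
\|\Gamma\|_{\nu,Q}^2\le C\sum_{i\ge0}\min\{1,2^i/Q\}^{2\nu}2^{-2is_*}\le CQ^{-2s_*}.
\]
Also $\|\Psi_*\|_{\nu,Q}=O(Q^{-\nu})=o(\epsilon_Q)$. This proves \eqref{eq:R1}. Together with \eqref{eq:pair} and \eqref{eq:osc}, it shows that $\Psi_*$ does not contribute to \eqref{eq:R2} or \eqref{eq:R3}.

It suffices to check these two limits for $\phi=e_{(\tau',\varsigma')}$ and $\eta=e_{J'}$. Put $\zeta=\zeta^{\varsigma,J}$ and $\zeta'=\zeta^{\varsigma',J'}$. By \eqref{eq:coef}, the contribution of $\lambda\Gamma$ to \eqref{eq:R2} is $c_{J'}/c_J$ times the left side of \eqref{eq:cov} with $\ell=\tau'-\tau$. Its contribution to \eqref{eq:R3} is $c_{J'}/c_J$ times the left side of \eqref{eq:rel} with $\ell=\tau'+\tau$. Lemma \ref{lem:erg}(ii) gives the required limits. We have discarded only countably many null sets, and none of them depends on $t$.
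\end{proof}

\begin{theorem}\label{thm:gauss}
Let $N\ge2$ and let $\Psi$ satisfy Assumption \ref{as:gauss}. There is an event of probability one on which, for every admissible pair and all $t\in[0,T]$, $\tau$, $\varsigma$, and $J$,
\begin{multline}\label{eq:band}
\lim_{Q\to\infty}\frac1{n_Q}\sum_{k\in B_Q}\langle k\rangle^me^{-\ii t|k|^2}\,\widehat{g^{\varsigma,J}}(k)\,\overline{\hat\rho(t,k-\tau)}\\
=\lambda c_J\ip{U_{N-1}(t)e_J}{a(e_{(\tau,\varsigma)})\Psi_t}.
\end{multline}
On this event, $\rho(t,\cdot)$ determines $U_1(t)$ for each $t$, and $\Psi$ has the Runge--Gross property.
\end{theorem}

\begin{proof}
Work on the event of Lemma \ref{lem:gauss}, which is defined in terms of $\Psi$ alone. Formula \eqref{eq:band} is \eqref{eq:formula} for the sequence $F_Q$. The state is resolving at every time, so Theorem \ref{thm:unique} gives the remaining claims.
\end{proof}

\section{Generic initial states}

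We now allow $X=\R^d$ as well as $\T^d$. A generic state contains, at infinitely many scales, a fast wave packet that passes through a given region at a given time. This packet takes the place of the Gaussian band.

\begin{theorem}\label{thm:generic}
Let $N\ge2$ and $0<s<\sigma$. The states with the Runge--Gross property contain a dense $G_\delta$ subset of $\cH_N^s$.
\end{theorem}

\begin{proof}
Choose $s<s_1<\nu<\sigma$ and a scalar test function $b\ne0$. Put
\[
k_j=(j,\dots,j^d),\qquad Q_j=|k_j|,\qquad\epsilon_j=Q_j^{-s_1},\qquad F_j=e^{\ii k_j\cdot x}b .
\]
As in the proof of Theorem \ref{thm:unique}, $F_j$ is fast. Fix $t\ge0$, $f\in\cD_1\setminus\{0\}$, and $\chi\in\cD_{N-1}$. Define $\Xi_j=a^*(S_{-t}(e^{\ii k_j\cdot x}f))\chi$ and
\[
\mathcal O_l=\bigcup_{j\ge l}\big\{\Psi\in\cH_N^s:\|\Psi-\epsilon_j\Xi_j\|_{\nu,Q_j}<\epsilon_j/l\big\},\qquad l\in\mathbb N .
\]
Each $\mathcal O_l$ is open. It is also dense. Indeed, for $L\in\cD_N$ we have $\|L\|_{\nu,Q_j}=O(Q_j^{-\nu})=o(\epsilon_j)$, so $L+\epsilon_j\Xi_j\in\mathcal O_l$ for large $j$, while $\|\epsilon_j\Xi_j\|_s=O(Q_j^{s-s_1})\to0$.

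Let $\Psi\in\bigcap_l\mathcal O_l$. Along a subsequence, $\|\Psi-\epsilon_j\Xi_j\|_{\nu,Q_j}=o(\epsilon_j)$. This gives \eqref{eq:R1}. By \eqref{eq:pair} and \eqref{eq:osc}, it also allows us to replace $\Psi$ by $\epsilon_j\Xi_j$ in \eqref{eq:R2}--\eqref{eq:R3}. For $\phi\in\cD_1$ and large $j$, \eqref{eq:CAR} and the disjointness of the Fourier supports give
\[
\ip{\Xi_j}{a^*(S_{-t}(F_j\phi))\eta}=\ip{\bar bf}\phi\ip\chi\eta,\qquad\ip{\Xi_j}{a^*(S_{-t}(\overline{F_j}\phi))\eta}=0 .
\]
So the subsequence of $F_j$ is a reference sequence of $\Psi$ for $(t,\bar bf,\chi)$.

Let $t$ run over the nonnegative rationals, and let $f$ and $\chi$ run over countable sets that are dense in $\mathfrak h$ and $\cH_{N-1}$. The function $b$ is real analytic, hence nonzero almost everywhere, so the functions $\bar bf$ have dense span. By Baire's theorem, the intersection of all the sets $\mathcal O_l$ is a dense $G_\delta$. Its elements are resolving at every rational time, and Theorem \ref{thm:unique} applies.
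\end{proof}

Van Leeuwen \cite{vL99} constructed, by Taylor expansion in time, a potential that reproduces a given density with a different interaction. Theorems \ref{thm:gauss} and \ref{thm:generic} limit the scope of such a statement. For the states in these theorems, if $N\ge3$ and $w\ne0$, no admissible non-interacting system started from the same state has the same density on any interval $[0,T]$.

\section{Kohn--Sham systems}

The Kohn--Sham scheme uses the Runge--Gross theorem a second time, with $w=0$ and a Slater determinant as initial state. Slater determinants are not typical elements of $\cH_N$, so they need a separate statement. Here $X=\T^d$.

\begin{theorem}\label{thm:KS}
Let $N\ge1$. Let $g_1,\dots,g_N$ be independent one-particle states that satisfy Assumption \ref{as:gauss} with the same $m$ and $\lambda$, and let $\Psi=a^*(g_1)\cdots a^*(g_N)1$. Almost surely, the following hold among all admissible pairs with $w=0$: the density at time $t$ determines every orbital $U_1(t)g_i$, and the density on $[0,T]$ determines $V$.
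\end{theorem}

\begin{proof}
Let $\chi_i=(-1)^{i-1}\prod_{l\ne i}a^*(g_l)1$, so that $a(f)\Psi=\sum_i\ip f{g_i}\chi_i$. For $\mu=e_{(\tau,\varsigma)}$, let $F_Q$ be the reference sequence of $g_i$ for $(t,\mu,1)$ given by Lemma \ref{lem:gauss}. If $g_i$ is replaced by $g_l$ with $l\ne i$ in \eqref{eq:R2}--\eqref{eq:R3}, both limits are zero, by the independent case of Lemma \ref{lem:erg}(ii). Moreover, $\Psi\in\cH_N^s$ for $s<s_*$, and $\|\Psi\|_{\nu,Q}\le C\sum_l\|g_l\|_{\nu,Q}\le C\epsilon_Q$. Hence $F_Q$ is a reference sequence of $\Psi$ for $(t,\mu,\chi_i)$.

For $w=0$ we have $U_n=U_1^{\otimes n}$, so $A_N(\mu)=a(U_1^*\mu)$. By Theorem \ref{thm:formula}, $\rho(t,\cdot)$ determines the numbers
\[
\sum_l\ip{\chi_i}{\chi_l}\ip\mu{U_1(t)g_l},\qquad1\le i\le N .
\]
Almost surely the $g_l$ are linearly independent, and then so are the $\chi_l$. Their Gram matrix is invertible, so every $U_1(t)g_l$ is determined.

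Put $u(t)=U_1(t)g_1$. Approximating $g_1$ by $H^2$ functions shows that $\ii\partial_tu+\Delta u=Vu$ in the sense of distributions. Thus $Vu$ is determined. It remains to show that, for each $t$, the zero set $E$ of $u=u(t)$ has measure zero.

Take $i=1$ and the constant function $\mu=e_{(0,1)}$. Let
\[
K_Q=\vartheta(D/Q),\qquad\vartheta(\xi)=\Big(\sum_{l=1}^d(2-2\cos\xi_l)\Big)^\sigma .
\]
Then $K_Qu(x)$ is a linear combination of the values $u(x+h/Q)$, with $h$ in a fixed finite subset of $\Z^d$. Since $\vartheta(\xi)\le C\min\{1,|\xi|\}^\sigma$, we have $[K_Q\Xi]_Q\le C\|\Xi\|$. So \eqref{eq:P1}, applied to the one-particle state $g_1$, gives $\|K_Qu\|\le C\epsilon_Q$.

The function $\vartheta$ is bounded below on $1\le|\xi|\le2$. By Lemmas \ref{lem:erg}(i) and \ref{lem:fast}(i), almost surely $\tilde F_Q=K_Q^{-1}F_Q$ is fast for all $t$. As $\vartheta$ is Lipschitz, $[K_Q(\tilde F_Q\phi)-F_Q\phi]_Q=O(Q^{-1})$ for $\phi\in\cD_1$. Now \eqref{eq:P1} and \eqref{eq:P2} give
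\begin{equation}\label{eq:zero}
\epsilon_Q^{-1}\ip{K_Qu}{\tilde F_Q\phi}\to\ip\mu\phi .
\end{equation}
By (F2) the left side is bounded by $C\|\phi\|_{L^4}$, so \eqref{eq:zero} holds for all $\phi\in L^4$.

Take $\phi=\mathbf 1_E\mu$, for which the right side is $|E|$. The function $K_Qu$ vanishes on $E_Q=E\cap\bigcap_h(E-h/Q)$, so the left side is bounded by $C|E\setminus E_Q|^{1/4}$. This tends to zero by the continuity of translations in $L^1$. Hence $|E|=0$.
\end{proof}

\section{Conclusion}

We have proved the Runge--Gross theorem for typical initial states, with Coulomb singularities and without analyticity in time. For Gaussian states, a band average of shifted correlations between the density and one realization of the initial state recovers the phases that the density appears to lose. The probabilistic part of the argument involves only the initial state, which is why a single null set works for all potentials.

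Uniqueness for every initial state remains open. Our argument needs a state that is less regular than the space $H^\sigma$ preserved by the dynamics, and on $\R^d$ it needs fast particles that arrive from far away. It therefore does not apply to exact bound states. It also gives no stability estimate, and it does not decide which functions are densities of a Kohn--Sham system.

\end{document}
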